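\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\se}{\mathsf e}
\begin{document}

\title{The order of the regularity threshold for the complex Ginzburg--Landau equation in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the complex Ginzburg--Landau equation with diffusion coefficient $\lambda+i\alpha$ and nonlinearity $(\kappa+i\beta)|u|^{q-2}u$ in a bounded domain of $\R^N$. Put
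\[
\cR=N\,\frac{q-2}{q}\,\frac{\alpha^2}{\lambda^2+\alpha^2}.
\]
For a dissipative nonlinearity, the classical $L^p$ estimate gives global regularity when $\cR<4/q$. We prove that there is an absolute constant $C_0$ such that, whenever $\cR\ge C_0$, some smooth compactly supported initial datum blows up in finite time. This holds for every nonzero value of $\kappa+i\beta$, in particular throughout the CGL-region. Hence the classical condition is optimal up to an absolute factor for $q\le4$. For $\beta=0$ the size of $\cR$ decides regularity for all powers. The singularities are asymptotically self-similar, and the proof uses no computer assistance.
\end{abstract}

\section{Introduction}

We study global regularity for the problem
\begin{equation}\tag{CGL}
\left\{
\begin{aligned}
&u_t-(\lambda+i\alpha)\Delta u-(\kappa+i\beta)|u|^{q-2}u-\gamma u=0&&\text{in }(0,T)\times\Omega,\\
&u=0&&\text{on }(0,T)\times\partial\Omega,\\
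&u(0)=u_0&&\text{in }\Omega .
\end{aligned}\right.
\end{equation}
Here $\Omega\subset\R^N$ is a smooth bounded domain, $N\ge2$, $q>2$ and $\lambda>0$. The numbers $\alpha,\beta,\gamma,\kappa$ are real, with $\kappa+i\beta\ne0$. We use the signs of Kuroda \& \^Otani \cite{KO}, so the nonlinearity is dissipative when $\kappa<0$. We write $\theta=\arctan(|\alpha|/\lambda)$.

The equation describes the amplitude of oscillations near the onset of an instability. Its dissipative version has an energy inequality but, when $\alpha\neq0$, no maximum principle. For this reason it serves as a model for the regularity problem of the Navier--Stokes equations \cite{DGL,PS}.

Two theories give global solutions in the dissipative case. The first rests on energy estimates and monotonicity. It yields global strong solutions for every $q$ and $N$ when $(\alpha/\lambda,\beta/\kappa)$ lies in the CGL-region \cite{OY,KOS}. This region contains all pairs with nonnegative product. For supercritical $q$ this theory does not say whether the solutions are bounded; see also \cite{KSZ} for monotone systems. The second theory rests on $L^p$ estimates \cite{DGL,GV,SYY}. It yields classical solutions, for every $\beta$, under the condition
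\begin{equation}\label{class}
N(q-2)(1-\cos\theta)<4 .
\end{equation}

Singular solutions with $\kappa\le0$ were computed by Plech\'a\v c \& \v Sver\'ak \cite{PS} and studied in \cite{BRW}. Their existence was proved in perturbative regimes by Rottsch\"afer \cite{Ro}, and with computer assistance by Dahne \& Figueras \cite{DF}. Dahne \& \v Sver\'ak \cite{DS} showed that they can cause non-uniqueness. These examples have strong dispersion of the focusing sign and lie outside the CGL-region. For the defocusing Schr\"odinger equation, where $\lambda=\kappa=0$, blow-up is known for particular dimensions and powers \cite{MRRS,OAI,BCGS}. None of these results indicates how far \eqref{class} is from being necessary.

For $\kappa>0$, the paper \cite{KO} establishes local well-posedness in $H^1_0$, a blow-up alternative and small global solutions when $q$ is Sobolev subcritical. Blow-up is known under restrictions on $\alpha$ and $\beta$; see for instance \cite{CDW,MZ}. There it is driven by the growth term $\kappa|u|^{q-2}u$.

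Our purpose is to show that \eqref{class} has the right order, whatever the nonlinear coefficient is. We prove that blow-up occurs as soon as
\[
\cR:=N\,\frac{q-2}{q}\,\sin^2\theta
\]
exceeds an absolute constant. Neither the sign of $\kappa$, nor the CGL-region, nor monotonicity of the nonlinearity prevents it. We know of no earlier published example of blow-up inside the CGL-region.

The main step is the construction of a self-similar profile. For large $\cR$, the profiles that are regular at the origin and those that decay at infinity agree up to an exponentially small term. This term is generated at a complex turning point, as in the problem of Kruskal \& Segur \cite{KS}, and we must make it vanish. We do not compute it. We only bound it from above as a holomorphic function of two parameters, and from below at one point. A lemma on plurisubharmonic functions then forces a real zero. The idea of obtaining zeros of a Stokes multiplier from its growth is classical for linear equations \cite{Si}.

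Section 2 fixes the notation and states the results. In Section 3 we solve the profile equation on two complex domains, and in Section 4 we estimate the difference between the two solutions. Sections 5, 6 and 7 contain the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\section{Preliminaries}

Put
\[
a=e^{i\theta},\qquad h=\frac2{q-2},\qquad H=1+h=\frac q{q-2}.
\]
After complex conjugation if necessary, a dilation of $\Omega$, and multiplication of $u$ by a positive constant, (CGL) becomes
\begin{equation}\label{eq}
u_t=a\Delta u+n(u)+\gamma u,\qquad n(u)=-hb|u|^{q-2}u,\qquad |b|=1 .
\end{equation}
The condition $\kappa\le0$ becomes $\Re b\ge0$. The case $\kappa<0$, $\beta=0$ becomes $b=1$.

We denote the $L^r$ norm by $\|\cdot\|_r$. The Dirichlet heat kernel satisfies Gaussian bounds for complex time \cite[Theorem 3.4.8]{Da}. Hence
\begin{equation}\label{heat}
\|e^{ta\Delta}f\|_\infty\le Ct^{-N/(2s)}\|f\|_s\qquad(1\le s\le\infty),
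\end{equation}
and $e^{ta\Delta}$ maps $L^\infty(\Omega)$ into $C_0(\Omega)$ for $t>0$. So each $u_0\in C_c^\infty(\Omega)$ generates a unique maximal solution $u\in C([0,T_m);C_0(\Omega))$. It is classical, and $\|u(t)\|_\infty\to\infty$ as $t\uparrow T_m$ if $T_m<\infty$. We call (CGL) \emph{regular} if $T_m=\infty$ for all such $u_0$, and \emph{singular} otherwise.

Our first result concerns the whole space and also allows $\theta=\pi/2$.

\begin{Thm}[Self-similar solutions]\label{T1}
There is an absolute constant $C_0$ with the following property. Let $0<\theta\le\pi/2$, $|b|=1$, $q>2$ and $\cR\ge C_0$. Then there are $\omega\in\R$ and a smooth, radial, nowhere vanishing function $U$ on $\R^N$ such that
\[
S(t,x)=(-t)^{-h\mu}\,U\bigl(x/\sqrt{-t}\bigr),\qquad \mu=\tfrac12+i\omega,
\]
solves $S_t=a\Delta S+n(S)$ for $t<0$. Moreover $\|U\|_\infty^{q-2}\le C_0\cR^{-1/4}$, and
\begin{equation}\label{decay}
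\sup_y\bigl[(1+|y|)^h|U(y)|+(1+|y|)^{h+1}|\nabla U(y)|\bigr]<\infty .
\end{equation}
\end{Thm}

\begin{Thm}[Blow-up in bounded domains]\label{T2}
Let $0<\theta<\pi/2$, $|b|=1$, $\gamma\in\R$ and $\cR\ge C_0$, and let $x_0\in\Omega$. For every sufficiently small $T>0$ there is $u_0\in C_c^\infty(\Omega)$ for which the solution of \eqref{eq} has $T_m=T$ and
\[
\lim_{t\uparrow T}\,(T-t)^{\frac1{q-2}}\,\|u(t)-S(t-T,\cdot-x_0)\|_{L^\infty(\Omega)}=0 .
\]
\end{Thm}

For comparison we record the opposite statement. Part (i) is the classical result quoted above. Part (ii) is a standard use of monotonicity, in the spirit of \cite{KSZ}.

\begin{Thm}[Global regularity]\label{T3}
Let $\kappa\le0$. Then (CGL) is regular if
\begin{enumerate}
\item[(i)] $N(q-2)(1-\cos\theta)<4$, or
\item[(ii)] $\beta=0$ and $N(1-\cos\theta)<4$.
\end{enumerate}
\end{Thm}

Since $1-\cos\theta\le\sin^2\theta$, these theorems give the following.

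\begin{Cor}[Order of the threshold]\label{Cor}
Let $\kappa\le0$.
\begin{enumerate}
\item[(i)] For every $\beta$, (CGL) is regular if $\cR<4/q$ and singular if $\cR\ge C_0$.
\item[(ii)] For $\beta=0$ and every $q>2$, it is regular if $\cR<4/3$ and singular if $\cR\ge C_0$.
\item[(iii)] If $N\sin^2\theta\ge2C_0$, then for every $\beta$ it is regular when $q-2<4/(N\sin^2\theta)$, and singular for all $q$ with $q-2\ge4C_0/(N\sin^2\theta)$.
\end{enumerate}
\end{Cor}

In (ii) one uses Theorem \ref{T3}(i) for $q\le3$ and Theorem \ref{T3}(ii) for $q\ge3$.

Let $\kappa<0$. Then $\Re[(n(u)-n(\hat u))\overline{(u-\hat u)}]\le C|u-\hat u|^2$ for $u$ in a bounded set and arbitrary $\hat u$. Thus every strong solution coincides with the classical one while the latter exists. In particular, the global strong solutions of \cite{OY,KOS} can become unbounded at every point of the CGL-region with $\cR\ge C_0$.

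The constant $C_0$ comes from a compactness argument and is not explicit. Since $\cR\le N$, our examples are high-dimensional. We do not determine the best constant, and we do not claim that the blow-up is stable. For $\beta\ne0$, the ratio of the two bounds in Corollary \ref{Cor}(i) grows with $q$.

\section{Solvability of Auxiliary Equations}

In Sections 3--5 the constants $C$, $c_0>0$ and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute. Let $N\ge3$ and put
\[
k=\frac N2-1,\qquad \delta=\sqrt{H/k},\qquad L=\log\frac{2\sin\theta}{\delta}.
\]
Then $e^{2L}\asymp(\theta/\delta)^2\asymp\cR$.

Write $U(y)=e^{h\Psi(w)}$ with $w=\log(|y|^2/4k)$, and set $Q=\Psi'$, $\tilde Q=\bar Q$ and $\Phi=e^{2\Re\Psi}$. The equation for $S$ becomes
\begin{equation}\label{sys}
\begin{aligned}
k^{-1}(Q'+hQ^2)+(1-\zeta)Q&=\zeta(\mu+b\Phi),&\zeta&=e^{w-i\theta},\\
k^{-1}(\tilde Q'+h\tilde Q^2)+(1-\tilde\zeta)\tilde Q&=\tilde\zeta(\tilde\mu+\bar b\Phi),&\tilde\zeta&=e^{w+i\theta},\\
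\Phi'&=(Q+\tilde Q)\Phi,
\end{aligned}
\end{equation}
where $\tilde\mu=\frac12-i\omega$. From now on $w$ and $\omega$ are complex, and $Q,\tilde Q,\Phi$ are independent holomorphic functions. The system has turning points at $w=\pm i\theta$. The \emph{mirror image} of a statement is obtained by conjugating it and exchanging the quantities with and without a tilde.

Put $g=\zeta/(1-\zeta)$, $v=w-i\theta$ and $\phi=\zeta-1-v$, so that $\phi'=\zeta-1$. Substitute
\begin{equation}\label{QE}
Q=g(\mu+b\Phi)+E,\qquad \tilde Q=\tilde g(\tilde\mu+\bar b\Phi)+\tilde E .
\end{equation}
The first equation of \eqref{sys} becomes
\begin{equation}\label{E}
E'=k\phi'E-\cN,\qquad \cN=g'(\mu+b\Phi)+gb\Phi(Q+\tilde Q)+hQ^2,
\end{equation}
and the second becomes its mirror image.

\medskip\noindent\emph{Parameters.} Fix $\psi\in[-\pi,\pi]$ with $e^{i\psi}=be^{-i\theta/2}$. Let $M\ge4$. For $(\rho,\vartheta)\in\C^2$ with $|\rho|<M$ and $|\vartheta|<M$, put
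\[
\omega=\frac{\vartheta-\psi}{L},\qquad \varepsilon=\frac\rho2e^{-L/2},\qquad c=\rho e^{i\vartheta},\qquad\tilde c=\rho e^{-i\vartheta}.
\]
We assume that $L\ge L_0(M)$ is large. The symbol $o(1)$ refers to $L\to\infty$ with $M$ fixed, uniformly in everything else. Thus $\omega$ and $\varepsilon$ are $o(1)$.

Let $R_0$ be a large absolute constant, on which the constants in this section do not depend. Define
\[
R(c)=\begin{cases}R_0&\text{if }c\neq0\text{ and }3\pi/8\le|\arg c|\le\pi,\\ R_0(1+|c|^2)&\text{otherwise,}\end{cases}
\]
and $R_M=R_0(1+M^2e^{2M})$. Take $R\in[R(c),R_M]$ and $\tilde R\in[R(\tilde c),R_M]$.

\medskip\noindent\emph{Domains.} Write $w=\xi+i\eta$. Let $\Gamma$ be the broken line formed by
\[
w(t)=i\theta-(\tfrac14+i)t,\qquad 0\le t\le\theta,
\]
and its mirror image. Its vertex is $w_0=-\theta/4$. From the strip $|\eta|\le\theta$ remove the wedge
\[
\{w(R\delta)+\xi'+i\eta':\ \eta'>2|\xi'|\}
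\]
and the mirror image of the same wedge with $\tilde R$ in place of $R$. The line $\Gamma$ divides the rest into a closed left part $\cD_-$ and a closed right part $\cD_+$. The set $\cD_+$ is convex, and so are the upper and lower halves of $\cD_-$. Hence both sets are star-shaped about $w_0$. On them $|v|\ge R\delta/5$.

Let $d=\operatorname{dist}(w,\{\pm i\theta\})$ and
\[
D=\min(|\zeta-1|,|\tilde\zeta-1|),\qquad \se=\frac{\delta^2e^\xi(1+e^\xi)}{D^3}.
\]
Then $D\asymp(1+e^\xi)\min(1,d)$, and so
\begin{equation}\label{small}
\delta^2(1+e^\xi)/D^2\lesssim R_0^{-2}\quad\text{on }\cD_\pm .
\end{equation}
If $d(w)\ge\theta/2$, then $d\gtrsim\theta$ on the segment $[w_0,w]$. If $|v|\le\theta/2$, the point of this segment at distance $s$ from $w$ has $d\asymp|v|+s$. In all cases
\begin{equation}\label{inte}
\int_{[w_0,w]}\se\,|dw'|\lesssim R_0^{-2}.
\end{equation}

\begin{Lem}\label{paths}
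Each point of $\cD_\pm$ is joined to $\pm\infty+i\theta$ by a polygonal path in $\cD_\pm$ along which
\[
\frac{d}{ds}\Re\phi\ge c_0|\zeta-1|,
\]
where $s$ is arclength. The same inequality holds along $\Gamma$ traversed upwards.
\end{Lem}

\begin{proof}
Let $t=\theta-\eta\in[0,\pi]$ and $\chi=-\arg(\zeta-1)\in[0,\pi]$. The derivative of $\Re\phi$ in the direction $e^{i\varphi}$ is $|\zeta-1|\cos(\varphi-\chi)$. For $t>0$ we have $\chi=(\pi+t)/2$ at $\xi=0$, and
\[
\partial_\xi\chi=-\frac{\sin t}{2(\cosh\xi-\cos t)}\in[-1/t,0].
\]
Hence $\chi\ge\pi/2$ if $\xi\le0$, and $\chi\le(\pi+t)/2+1/4$ if $\xi\ge-t/4$. Also $\chi\ge\pi/2$ if $t\ge\pi/2$.

In $\cD_-$, move in the direction $-1+2i$ until $t=0$, and then to the left. In $\cD_+$, move in the direction $-1+4i$ while $t>\pi/2$, then in the direction $1+2i$ until $t=0$, and then to the right. These paths stay in $\cD_\pm$. Since $3\pi/4+1/4-\arctan2<\pi/2$, the quantity $|\varphi-\chi|$ stays below an absolute constant smaller than $\pi/2$. The same is true on the two halves of $\Gamma$, whose directions are $-1+4i$ and $1+4i$.
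\end{proof}

Next we solve the equation for $\Phi$ when $E$ and $\tilde E$ are given. Put
\[
G=p^\mu\tilde p^{\tilde\mu},\qquad p=\frac{i(\zeta-1)}{2\sin\theta},\qquad \tilde p=\frac{-i(\tilde\zeta-1)}{2\sin\theta}.
\]
We use principal powers; $p$ and $\tilde p$ have nonnegative real parts in the strip. We have $G'/G=-\mu g-\tilde\mu\tilde g$. Where $d\gtrsim\theta$ we have $|G|\asymp D/\theta$. For $|v|\le\theta/2$ we have
\[
p=e^{-L}(iv/\delta)e^{O(|v|)},\qquad \tilde p=e^{i\theta}e^{O(|v|/\theta)} .
\]
For such $v$ and for $\rho\ne0$, the choice of $\psi$ gives
\begin{equation}\label{G}
\frac G\varepsilon=\frac{2b}{c}\Bigl(\frac{iv}\delta\Bigr)^{\mu}\exp O\Bigl(|\omega|+\frac{|v|}\theta\Bigr).
\end{equation}

\begin{Lem}\label{slow}
Let $E,\tilde E$ be holomorphic on $\cD_\pm$, with $|E|,|\tilde E|\le R_0\se$. Then the last equation of \eqref{sys}, with \eqref{QE} and $\Phi(w_0)=\varepsilon/G(w_0)$, has a holomorphic solution on $\cD_\pm$. It depends holomorphically on $(\rho,\vartheta,E,\tilde E)$. It vanishes identically if $\rho=0$. If $\rho\ne0$, then $Y=1/\Phi$ satisfies
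\begin{equation}\label{Y}
|Y|\asymp1+|G/\varepsilon| .
\end{equation}
\end{Lem}

\begin{proof}
Let $\rho\neq0$. The function $Y$ solves the linear equation
\begin{equation}\label{Yeq}
Y'=-(\mu g+\tilde\mu\tilde g+E+\tilde E)Y-(bg+\bar b\tilde g).
\end{equation}
Put $\cE=\int_{w_0}^w(E+\tilde E)$. By \eqref{inte}, $\cE=O(1/R_0)$. We have
\begin{equation}\label{Yform}
Y=\frac{Ge^{-\cE}}{\varepsilon}\Bigl(1-\varepsilon\int_{w_0}^w\frac{(bg+\bar b\tilde g)e^{\cE}}{G}\,dw'\Bigr).
\end{equation}
It suffices to prove \eqref{Y}. Indeed, the reciprocal of \eqref{Yform} then defines $\Phi$ holomorphically, also at $\rho=0$.

If $d(w)\ge\theta/2$, the integral in \eqref{Yform} is $O(\theta\int e^\xi D^{-2}|dw'|)=O(1)$. Since $|G|\gtrsim1$ and $\varepsilon=o(1)$, \eqref{Y} follows.

Now let $|v|\le\theta/2$; the neighbourhood of $-i\theta$ is the mirror image. The function $Y+2b$ solves \eqref{Yeq} with the last term replaced by
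\[
2ib\omega g+(2b\tilde\mu-\bar b)\tilde g+2b(E+\tilde E).
\]
At a point $w'=i\theta+v'$ of $[w_0,w]$, this is $O(|\omega|/|v'|+1/\theta+R_0\se)$. Moreover $|G(w)/G(w')|\lesssim|v/v'|^{1/4}$. Variation of constants gives
\begin{equation}\label{Ynear}
Y=\varepsilon^{-1}Ge^{-\cE}-2b+O\bigl(|\omega|+(|v|/\theta)^{1/4}+1/R_0\bigr).
\end{equation}
This proves \eqref{Y} where $|G/\varepsilon|$ exceeds a large absolute constant.

At the remaining points, \eqref{G} shows that $|v|/\delta$ is bounded in terms of $M$. Then \eqref{G} and \eqref{Ynear} give
\[
Y=2b(\Upsilon-1)+O(1/R_0)+o(1),\qquad \Upsilon=c^{-1}(iv/\delta)^{1/2},\qquad|\Upsilon|\lesssim1 .
\]
Note that $|\arg (iv)^{1/2}|\le\pi/4$. If $|\arg c|\ge3\pi/8$, then $|\arg\Upsilon|\ge\pi/8$. Otherwise $|v|/\delta\ge R_0|c|^2/5$, so that $|\Upsilon|\ge2$. In both cases $|\Upsilon-1|\ge\sin(\pi/8)$, and $|Y|\asymp1$.
\end{proof}

\begin{Prop}\label{aux}
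On each of $\cD_\pm$ the system \eqref{sys} has a solution $(Q_\pm,\tilde Q_\pm,\Phi_\pm)$ of the form \eqref{QE}, with $\Phi_\pm$ as in Lemma \ref{slow} and
\begin{equation}\label{bds}
|E_\pm|+|\tilde E_\pm|\lesssim\se,\qquad |Q_\pm|+|\tilde Q_\pm|\lesssim e^\xi/D .
\end{equation}
These solutions have the following properties.
\begin{enumerate}
\item[(i)] Increasing $R$ or $\tilde R$ only restricts them to smaller domains.
\item[(ii)] For $R=\tilde R=R_M$, they are holomorphic in $(\rho,\vartheta)$.
\item[(iii)] For $R=\tilde R=R_M$ and real $(\rho,\vartheta)$, we have $\tilde Q_\pm(w)=\overline{Q_\pm(\bar w)}$ and $\Phi_\pm(w)=\overline{\Phi_\pm(\bar w)}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Consider pairs $(E,\tilde E)$ that are continuous on $\cD_\pm$ and holomorphic inside, with the norm $\sup\max(|E|,|\tilde E|)/\se$. For a pair of norm less than $R_0$, define $\Phi$ by Lemma \ref{slow}. Map the pair to
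\begin{equation}\label{map}
\int_w^{\pm\infty+i\theta}e^{k(\phi(w)-\phi(w'))}\cN(w')\,dw'
\end{equation}
and its mirror image. The integral does not depend on the path. A fixed point solves \eqref{E} and its mirror image.

By \eqref{Y} and \eqref{small}, we have $|\Phi|\lesssim1$ and $|Q|+|\tilde Q|\lesssim e^\xi/D$. Hence
\[
|\cN|\lesssim He^\xi(1+e^\xi)/D^2=kD\se .
\]
Also $|\nabla\log\se|\lesssim(1+e^\xi)/D\lesssim kD/R_0^2$. Integrate along the path of Lemma \ref{paths}. Then \eqref{map} is bounded by
\[
C\se(w)\int_0^\infty kD\exp\Bigl(-\frac{c_0}2\int_0^skD\,ds'\Bigr)ds\le C_1\se(w),
\]
where $C_1$ is absolute.

So our map sends the open ball of radius $R_0$ holomorphically into the closed ball of radius $C_1$. Take $R_0\ge3C_1$. By Cauchy's estimate, the map is a contraction on the smaller ball, with constant $1/2$. Properties (i) and (iii) follow from the uniqueness of the fixed point. Property (ii) follows from the uniform convergence of the iterates.
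\end{proof}

\section{Estimates for the Matching Function}

On $\Gamma\cap\cD_\pm$ put $X=E_--E_+$ and $\tilde X=\tilde E_--\tilde E_+$. Let $t_1=R\delta$, and define
\[
A=k\phi'-gb\Phi_--h(Q_-+Q_+),\qquad \cW(t)=\exp\Re\int_{w(t_1)}^{w(t)}A\,dw .
\]
Below, functions of $w$ are evaluated at $w(t)$, with $t_1\le t\le\theta$. There $D\asymp t$, and $H/t\le kt/R_0^2$. Lemma \ref{paths}, its mirror image and \eqref{bds} give
\begin{equation}\label{rates}
\Re(A\dot w)\le-c_0kt,\qquad \Re(\tilde A\dot w)\ge c_0kt,
\end{equation}
where $\dot w=-(\frac14+i)$ and $\tilde A$ is the mirror image of $A$.

\begin{Lem}\label{prop}
Let $\rho\ne0$. For $t_1\le t\le\theta$,
\[
|X(w(t))|\le C\,\cW(t)\,|X(w(t_1))|+\tfrac12|\tilde X(w_0)| .
\]
The mirror image holds on the lower half of $\Gamma$.
\end{Lem}

\begin{proof}
Put $J(t)=\int_t^\theta(|X|+|\tilde X|)\,dt'$ and $m=|\tilde X(w_0)|$. Since $Y_-(w_0)=Y_+(w_0)$, equation \eqref{Yeq} gives
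\[
(Y_--Y_+)(w)=-\int_{w_0}^w\frac{G(w)}{G(w')}\,e^{\cE_-(w')-\cE_-(w)}\,\bigl[Y_+(X+\tilde X)\bigr](w')\,dw' .
\]
Here $|G(w)|\lesssim|G(w')|$. So \eqref{Y} yields $|Y_--Y_+|\lesssim|Y_+|J$, and hence $|\Phi_--\Phi_+|\lesssim J$. Subtracting the two copies of \eqref{E}, and those of its mirror image, we obtain
\begin{equation}\label{lin}
|X'-AX|\lesssim\frac{|\tilde X|}{t}+\frac{HJ}{t^2},\qquad
|\tilde X'-\tilde A\tilde X|\lesssim\frac{|X|}{t}+\frac{HJ}{t^2}.
\end{equation}
The integrals of the right-hand sides over $[t,\theta]$ are $O(HJ(t)/t)$. Integrating the resulting inequalities for $|X|$ and $|\tilde X|$ and using \eqref{rates}, we get
\begin{align*}
c_0kt\int_t^\theta|X|\,dt'&\le|X|+CHJ/t,\\
|\tilde X|+c_0kt\int_t^\theta|\tilde X|\,dt'&\le m+CHJ/t .
\end{align*}
Add these inequalities and absorb $CHJ/t\le CktJ/R_0^2$. This gives $J\lesssim(|X|+m)/(kt)$. The second inequality then gives $|\tilde X|\lesssim m+\delta^2t^{-2}|X|$. Hence, by \eqref{lin},
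\[
|X'-AX|\lesssim\delta^2t^{-3}|X|+m/t .
\]
We have $\int_{t_1}^\infty\delta^2t^{-3}dt\le R_0^{-2}$. By \eqref{rates} we also have
\[
\int_{t_1}^t\frac{\cW(t)}{\cW(t')}\frac{dt'}{t'}\lesssim\frac1{kt_1^2}\le R_0^{-2}.
\]
Gronwall's inequality proves the lemma if $R_0$ is large.
\end{proof}

We now fix $R_0$, and let the absolute constants depend on it. Put $t_M=R_M\delta$ and $w_M=w(t_M)$. The \emph{matching function} is
\[
F(\rho,\vartheta)=\delta\,R_M^{-h}\,e^{-k\phi(w_M)}\,X(w_M).
\]
By Proposition \ref{aux}, it is holomorphic for $|\rho|,|\vartheta|<M$ and does not depend on the choice of $R$ and $\tilde R$. The normalization is chosen so that the constants in the next statement are independent of $M$.

\begin{Prop}\label{match}
For $L\ge L_0(M)$ the following hold.
\begin{enumerate}
\item[(i)] $H^{-1}\log|F(\rho,\vartheta)|\le CR(c)^2-\log(1+|c|)$.
\item[(ii)] $H^{-1}\log|F(0,\psi)|\ge-C$.
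\item[(iii)] If $F(\rho,\vartheta)=0$ with $\rho>0$ and $\vartheta\in\R$, then the two solutions of Proposition \ref{aux} agree at $w_0$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) By continuity we may assume $\rho\neq0$. Take $R=R(c)$ and $\tilde R=R_M$. By \eqref{bds}, $|X|+|\tilde X|\lesssim1/\delta$ on $\Gamma$. Apply Lemma \ref{prop} and its mirror image at $t=\theta$, and use \eqref{rates}. This gives
\[
|\tilde X(w_0)|\lesssim\delta^{-1}e^{-c_0k\theta^2/4}.
\]
Now $k\theta^2\ge He^{2L}/4$ and $k|\phi(w_M)|\lesssim HR_M^2$. So for large $L$, the term $\frac12|\tilde X(w_0)|$ in Lemma \ref{prop} contributes at most $(1+|c|)^{-H}$ to $|F|$.

It remains to compute $\cW(t_M)$. We use the identities
\[
gb\Phi_-=Q_--E_--\mu g,\qquad Q_\pm=-\frac{Y_\pm'}{Y_\pm}-\tilde Q_\pm,\qquad g=-\frac{\zeta'}{\zeta-1}.
\]
The integrals of $|E_\pm|$ and $|\tilde Q_\pm|$ over $[t_1,t_M]$ are $O(1)$. On this interval, \eqref{G} and \eqref{Y} give $|Y_\pm|\asymp1+|c|^{-1}(t/\delta)^{1/2}$. Since $R_M\ge|c|^2$, it follows that
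\[
\cW(t_M)=e^{O(H)}\,\bigl|e^{k\phi(w_M)-k\phi(w(t_1))}\bigr|\,
\Bigl(\frac{R_M^{1/2}}{|c|+R^{1/2}}\Bigr)^{2h+1}\Bigl(\frac{R}{R_M}\Bigr)^{1/2}.
\]
The total power of $R_M$ is $h$, and it cancels against the normalization of $F$. Since $k|\phi(w(t_1))|\lesssim HR^2$ and $2h+1\ge H$, we obtain (i).

(ii) Here $\Phi_\pm=0$, $\mu=1/2$ and $Q_\pm=g/2+E_\pm$. Put
\begin{align*}
U_-&=(1-\zeta)^{-h/2}\exp\Bigl(h\int_{-\infty}^wE_-\Bigr),\\
U_+&=(k(\zeta-1))^{-h/2}\exp\Bigl(-h\int_w^{+\infty}E_+\Bigr).
\end{align*}
Then $U_\pm'/U_\pm=hQ_\pm$. As functions of $s=k\zeta$, both solve Kummer's equation
\[
sU_{ss}+(k+1-s)U_s-\tfrac h2U=0 .
\]
Moreover $U_-\to1$ as $s\to0$, and $U_+\sim s^{-h/2}$ as $s\to+\infty$. So they are the Kummer and Tricomi functions. Their Wronskian in $s$ is $-\Gamma(k+1)s^{-k-1}e^s/\Gamma(h/2)$ \cite[13.2.34]{NIST}. Therefore
\[
|X|=|Q_--Q_+|=\frac{\Gamma(k+1)e^kk^{-k}}{2\,\Gamma(1+h/2)}\cdot\frac{|e^{k\phi}|}{|U_-U_+|}.
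\]
By \eqref{inte}, $|U_-U_+|=(HR_M^2)^{-h/2}e^{O(h)}$ at $w_M$. Also $\Gamma(k+1)e^kk^{-k}\ge\sqrt k\ge1/\delta$ and $\Gamma(1+h/2)\le H^{h/2}$. Hence $|F(0,\psi)|\ge e^{-CH}$.

(iii) Take $R=\tilde R=R_M$. We have $X(w_M)=0$, and by symmetry $\tilde X(\bar w_M)=0$. Lemma \ref{prop} gives
\[
|X(w_0)|\le\tfrac12|\tilde X(w_0)|\le\tfrac14|X(w_0)|,
\]
so both quantities vanish. Finally, $\Phi_-(w_0)=\Phi_+(w_0)$ by construction.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We use three standard facts about plurisubharmonic (psh) functions; see \cite[Sections 3.2 and 4.1]{Ho} and \cite[Theorem 7.1]{BT}.
\begin{enumerate}
\item[(P1)] Let $f_j$ be psh on a domain and locally uniformly bounded above. Either $f_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a psh function.
\item[(P2)] Let $f_j\to f$ in $L^1_{\rm loc}$, all functions being psh. Then $\limsup_j\sup_Kf_j\le\sup_Kf$ for every compact $K$. Moreover $\limsup_jf_j=f$ outside a pluripolar set.
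\item[(P3)] A nonempty open subset of $\R^2$ is not pluripolar in $\C^2$.
\end{enumerate}

\begin{Lem}[Existence of a real zero]\label{zero}
For every $K>0$ there is $M\ge4$ with the following property. Let $F$ be holomorphic for $|\rho|,|\vartheta|<M$. Let $H>0$ and $\psi\in[-\pi,\pi]$, and put $f=H^{-1}\log|F|$ and $c=\rho e^{i\vartheta}$. Assume that
\begin{enumerate}
\item[(a)] $f\le K(1+|c|)^4$ everywhere;
\item[(b)] $f\le K-\log(1+|c|)$ when $c\ne0$ and $3\pi/8\le|\arg c|\le\pi$;
\item[(c)] $f(0,\psi)\ge-K$.
\end{enumerate}
Then $F$ has a zero with $\rho>0$ and $\vartheta\in\R$.
\end{Lem}

\begin{proof}
Suppose not. Take counterexamples $F_j$, with $M_j\to\infty$. By (a), (c) and (P1), a subsequence of the functions $f_j$ converges in $L^1_{\rm loc}(\C^2)$ to a psh function $f$. It satisfies (a), and it satisfies (b) in the open sector.

For fixed $c$, the function $\vartheta\mapsto f(ce^{-i\vartheta},\vartheta)$ is subharmonic or identically $-\infty$ on $\C$. It is bounded above, hence constant. Thus $f=f_*(c)$, where $f_*$ is subharmonic on $\C$. By (c) and (P2), $f_*(0)\ge-K$.

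We claim that $f_*$ is harmonic on $\C\setminus\{0\}$. Introduce coordinates $(z,\tilde z)$ by
\[
\rho=e^{(z+\tilde z)/2},\qquad\vartheta=\frac{z-\tilde z}{2i},\qquad\text{so that } c=e^z .
\]
By assumption, $F_j$ has no zeros on the part of the real plane $\tilde z=\bar z$ where it is defined. Fix $z_0\in\C$, and consider the psh functions
\[
m_j(\ell,\tilde\ell)=\frac1{2\pi}\int_0^{2\pi}f_j(z_0+\ell e^{i\varphi},\,\bar z_0+\tilde\ell e^{-i\varphi})\,d\varphi .
\]
They converge in $L^1_{\rm loc}$ to $m(|\ell|)$, where $m(t)$ is the mean of $f_*(e^z)$ over the circle $|z-z_0|=t$.

Let $0<t'<t<s$ and $r=\sqrt{ts}$. For large $j$, the function
\[
\ell\mapsto F_j(z_0+\ell,\,\bar z_0+r^2/\ell)
\]
is holomorphic near the annulus $t'\le|\ell|\le r$. On the circle $|\ell|=r$ it is the restriction of $F_j$ to the boundary of a disc in the real plane. That disc contains no zero of $F_j$, so the winding number on $|\ell|=r$ is zero. By the argument principle, the winding number is nonpositive on every smaller circle that is free of zeros. By Jensen's formula, the circular mean of the logarithm of the modulus is therefore nonincreasing in the radius on $[t',r]$. This says that
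\[
m_j(t,s)\le m_j(t',ts/t').
\]
By (P2), it follows that $\limsup_jm_j(t,s)\le m(t')$. By (P2) and (P3), the left-hand side equals $m(t)$ for a dense set of pairs $(t,s)$ with $0<t<s$. Since $m$ is continuous and nondecreasing on $(0,\infty)$, it is constant. As $z_0$ was arbitrary, the claim follows.

Since $f_*(0)>-\infty$, the measure $\Delta f_*$ has no atom at $0$. So $f_*$ is harmonic on $\C$, and by (a) it is a harmonic polynomial. By (b), it tends to $-\infty$ in a sector of opening $5\pi/4$. This is impossible, because the leading homogeneous part of a nonconstant harmonic polynomial is positive on some ray of every sector of opening greater than $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{match}, the matching function satisfies (a)--(c) with an absolute constant $K$. Fix the corresponding $M$ from Lemma \ref{zero}. It is absolute too. If $C_0$ is large, then $\cR\ge C_0$ implies $N\ge3$ and $L\ge L_0(M)$. We obtain a zero of $F$ with $\rho>0$ and $\vartheta\in\R$, so that $\omega$ is real.

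By Proposition \ref{match}(iii), the two solutions join to a solution of \eqref{sys} on the whole real axis. There $\tilde Q=\bar Q$ and $\Phi>0$. Choose $\Psi$ with $\Psi'=Q$ and $2\Re\Psi=\log\Phi$, and put $U=e^{h\Psi}$. Then
\[
a\Delta U-\tfrac12y\cdot\nabla U-h\mu U+n(U)=0\qquad\text{for }y\ne0 .
\]
By \eqref{bds}, $Q=O(e^w)$ as $w\to-\infty$. So $U$ extends to a $C^1$ function with $U(0)\ne0$, and it solves the equation weakly across the origin. Elliptic regularity shows that $U$ is smooth.

On the real axis, \eqref{Y} gives
\[
|U|^{q-2}=\Phi\lesssim\varepsilon\theta/D\lesssim\varepsilon\lesssim\cR^{-1/4}.
\]
Finally, $D\asymp|y|^2/k$ for large $|y|$, and $|\nabla U|=2h|QU|/|y|$ with $Q$ bounded. This gives \eqref{decay}.
\end{proof}

\section{Proof of Theorem \ref{T2}}

We now cut off $S$ and correct the error. The argument is a version of the Lyapunov--Perron method; compare \cite{BCGS,DS}. In this section, constants may depend on all the data except $T$. We take $x_0=0$ and shift the time interval to $[-T,0)$. We write $n'$ for the real-linear derivative of $n$.

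\begin{Lem}\label{linear}
There is $\nu\in(0,\min(1,h/2))$ with the following property. Put
\[
\varsigma=\frac h2-\nu,\qquad\|z\|_*=\sup_{t<0}\,(-t)^\varsigma\|z(t)\|_\infty .
\]
To each $z\in C((-\infty,0);C_0(\R^N))$ with $\|z\|_*<\infty$ one can assign, real-linearly, a mild solution $v$ of
\[
v_t=a\Delta v+n'(S)(v+z)\qquad\text{in }(-\infty,0)\times\R^N
\]
such that $\|v\|_*+\|\sqrt{-t}\,\nabla v\|_*\le C\|z\|_*$.
\end{Lem}

\begin{proof}
Put $\tau=-\log(-t)$, and write $v=(-t)^{-h\mu}V(\tau,x/\sqrt{-t})$. Define $Z$ from $z$ in the same way. The equation becomes
\[
V_\tau=(a\Delta-\tfrac12y\cdot\nabla-h\mu)V+B(V+Z),\qquad B=n'(U).
\]
The operator in parentheses generates the semigroup
\[
(P_0(\tau)V)(y)=e^{-h\mu\tau}\bigl(e^{a(1-e^{-\tau})\Delta}V\bigr)(e^{-\tau/2}y)
\]
on $C_0(\R^N)$, and $\|P_0(\tau)\|\le Ce^{-h\tau/2}$. Let $P$ be the semigroup obtained by adding $B$.

The coefficients of $B$ vanish at infinity. By the Arzel\`a--Ascoli theorem, $BP_0(s)$ is compact for $s>0$. Hence
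\[
P(1)-P_0(1)=\int_0^1P(1-s)BP_0(s)\,ds
\]
is compact \cite[Theorem C.7]{EN}. After complexification, the essential spectral radius of $P(1)$ is therefore at most $e^{-h/2}$. The spectrum outside the closed disc of that radius is discrete.

Choose $\nu$ so that the circle of radius $e^{-\nu}$ does not meet the spectrum. Then $e^{\nu\tau}P(\tau)$ has an exponential dichotomy. Integrate the stable part of $BZ$ from $\tau=-\infty$ and the unstable part from $\tau=+\infty$. This produces a solution with
\[
\sup_\tau e^{\nu\tau}\|V(\tau)\|_\infty\le C\sup_\tau e^{\nu\tau}\|Z(\tau)\|_\infty ,
\]
which is the bound for $\|v\|_*$. The gradient bound follows from Duhamel's formula on $[2t,t]$, since $|n'(S)|\le C/(-t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ on a ball $\mathcal B$ centred at $0$. Consider $z\in C([-T,0);C_0(\Omega))$ with $z(-T)=0$ and $\|z\|_*\le1$. Extend $z$ by zero outside $\Omega$ and for $t<-T$, and let $v$ be given by Lemma \ref{linear}. Put
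\[
u=\chi(S+v)+z .
\]
Then $u$ solves \eqref{eq} provided that
\begin{equation}\label{fp}
z(t)=\int_{-T}^te^{(t-s)a\Delta}\mathcal G[z](s)\,ds,
\end{equation}
where the semigroup is the Dirichlet one and
\[
\mathcal G[z]=n(u)-\chi n(S)-\chi n'(S)(v+z)+\gamma u+a[\Delta,\chi](S+v).
\]
We claim that, as $T\to0$,
\begin{equation}\label{Gest}
\begin{aligned}
\|\mathcal G[0](t)\|_\infty&\le o(1)(-t)^{-1-\varsigma},\\
\|\mathcal G[z_1](t)-\mathcal G[z_2](t)\|_\infty&\le o(1)(-t)^{-1-\varsigma}\|z_1-z_2\|_* .
\end{aligned}
\end{equation}

By \eqref{decay}, $S$ and $\nabla S$ are bounded outside $\mathcal B$, uniformly in $t$. So $|\mathcal G[0]|\le C(-t)^{-h/2}$. Since $\nu<1$, this gives the first bound.

For the second bound, note that on $\mathcal B$
\[
\mathcal G[z]=n(S+v+z)-n(S)-n'(S)(v+z)+\gamma u .
\]
There $(-t)^{h/2}|S|\le C$ and $(-t)^{h/2}|v+z|\le CT^\nu$. The map $n'$ is homogeneous of degree $2/h$ and uniformly continuous on bounded sets. So this expression is Lipschitz in $v+z$ with constant $o(1)/(-t)$. Outside $\mathcal B$ we have $|u|\le C(-t)^{-\varsigma}$, and hence $|n'(u)|\le C(-t)^{-1+2\nu/h}$. The commutator contributes at most $C(-t)^{-1/2-\varsigma}\|z_1-z_2\|_*$. This proves \eqref{Gest}.

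By \eqref{heat} with $s=\infty$, and since $\varsigma>0$, the right-hand side of \eqref{fp} defines a contraction on our set of functions $z$ when $T$ is small. Its fixed point gives a solution $u\in C([-T,0);C_0(\Omega))$ with
\[
\|u(t)-S(t)\|_{L^\infty(\Omega)}\le C(-t)^{-h/2+\nu}.
\]
For $t\le-T$, the function $v$ solves a homogeneous linear parabolic system. Its coefficients are smooth, because $S$ is smooth and does not vanish. Therefore $u(-T)=\chi\,(S+v)(-T)$ belongs to $C_c^\infty(\Omega)$. Since $h/2=1/(q-2)$ and $U(0)\ne0$, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{T3}}

\begin{proof}
Let $r=2/(1-\cos\theta)\ge2$. If $\theta=0$, take any sufficiently large $r$ instead. For $f$ vanishing on $\partial\Omega$, write $\bar f\nabla f/|f|=A+iB$ with real vectors $A,B$. Then
\begin{multline*}
\Re\Bigl(a\int|f|^{r-2}\bar f\Delta f\Bigr)\\
=-\int|f|^{r-2}\bigl[\cos\theta\,((r-1)|A|^2+|B|^2)-(r-2)\sin\theta\,A\cdot B\bigr]\le0,
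\end{multline*}
because $(r-2)\tan\theta\le2\sqrt{r-1}$. Since $\Re b\ge0$, it follows that $\|u(t)\|_r\le e^{\gamma t}\|u_0\|_r$.

In case (i), $|u|^{q-2}$ is thus bounded in $L^s$ on bounded time intervals, with $s=r/(q-2)>N/2$. Duhamel's formula, \eqref{heat} and the singular Gronwall inequality then bound $\|u(t)\|_\infty$.

In case (ii) we have $b=1$, so $-n$ is monotone. The same estimate therefore applies to $u(t+\epsilon)-u(t)$, and it bounds $\|u_t(t)\|_r$ on bounded time intervals. Multiply \eqref{eq} by $\bar a$. Since $\Re\bar a>0$, Kato's inequality gives
\[
-\Delta|u|\le|u_t|+|\gamma||u| .
\]
As $r>N/2$, this bounds $\|u(t)\|_\infty$. In both cases $T_m=\infty$.
\end{proof}

\end{document}
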